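# The sharp half-plane of meromorphy for complex powers of smooth functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** To every real formal power series $F$ in $n$ variables we attach a number $\kappa(F)$. For every $C^\infty$ function $f$ with Taylor series $F$, the germ of $|f|^s$ continues meromorphically to $\operatorname{Re}s>-\kappa(F)$. For a generic such $f$, the line $\operatorname{Re}s=-\kappa(F)$ is a natural boundary. The same number governs the asymptotic expansion of oscillatory integrals with phase $f$. We prove that $\kappa(F)$ is rational or infinite, by showing that the uniform oscillation index of every smooth critical point is rational. In three variables, the critical integrability index of a smooth function is rational and is determined by its Taylor series. Both assertions fail in four variables.

## 1. Introduction

For real-valued $f\in C^\infty(\mathbb R^n)$ and $\varphi\in C_c^\infty(\mathbb R^n)$, put
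$$Z_f(\varphi;s)=\int|f|^s\varphi\,dx\quad(\operatorname{Re}s>0),\qquad I(f,\varphi;\lambda)=\int e^{i\lambda f}\varphi\,dx .$$
Let $c_a(f)$ be the supremum of the $c$ for which $|f|^{-c}$ is integrable near $a$.

### Known results

Gel'fand asked whether $Z_f$ continues meromorphically to $\mathbb C$. For analytic $f$ it does [BG, At]. Kamimoto and Nose [KN2] showed that a flat perturbation of $x^ay^b$ can create a singularity that is not a pole. This raised two problems for smooth $f$: how far does meromorphy extend, and what stops it?

The best general result is Kamimoto's theorem in two variables [Ka], which builds on [KN3]. Let $\mu_0$ be the largest multiplicity of a real branch of the Taylor series. Then $Z_f$ is meromorphic for $\operatorname{Re}s>-1/\mu_0$, and on $\mathbb C$ if $\mu_0\le1$. This was known to be sharp for certain monomial Taylor series [KN2, No]. In higher dimensions, continuation was known for special classes of smooth functions [KN1].

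Whether the non-polar singularities are isolated is asked in [KN2, No]. The recent paper [KMN] notes that no example with a singularity off the real axis is known. Greenblatt [Gr] computed $c_0(f)$ from the Taylor series in two variables.

### Results

Let $n\ge2$, and let $F\in\mathbb R[[x_1,\dots,x_n]]$ have no constant or linear term. Let $\mathcal E(F)$ be the set of $f\in C^\infty(\mathbb R^n)$ with Taylor series $F$ at $0$. It is a nonempty closed affine subspace of $C^\infty(\mathbb R^n)$, and hence a Baire space.

We use the smooth version of Arnold's *uniform oscillation index* [AGV]. For $g$ smooth near $a$, let $u(g,a)$ be the supremum of the $\beta\ge0$ for which there are $k,\delta,C$ and a ball $B$ about $a$ such that
$$|I(g+v,\psi;\lambda)|\le C\lambda^{-\beta}\|\psi\|_{C^k}$$
for all $\lambda\ge1$, all $\psi\in C_c^\infty(B)$, and all $v\in C_c^\infty(\mathbb R^n)$ with $\|v\|_{C^k}<\delta$. Define
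$$\kappa(F)=\inf_{f\in\mathcal E(F)}\ \liminf_{a\to0,\ a\ne0}u(f,a).$$
The origin itself is excluded, and its singularity may be much worse.

For $F\neq0$ let $b_F$ be the Bernstein–Sato polynomial of $F$. Let $\mathcal R(F)$ be the set of positive rationals $\alpha$ such that $b_F(j-\alpha)=0$ for some integer $j\ge0$. It is a finite union of arithmetic progressions and contains the positive integers.

**Theorem A (continuation).** Let $0<\beta<\kappa(F)$. There is $K$ with the following property. For every $f\in\mathcal E(F)$ and every Taylor polynomial $P$ of $F$ of order at least $K$, there is a neighbourhood $V$ of $0$ such that for all $\varphi\in C_c^\infty(V)$:

1. $I(f,\varphi;\lambda)-I(P,\varphi;\lambda)=O(\lambda^{-\beta})$, and $(Z_f-Z_P)/\Gamma(s+1)$ is holomorphic for $\operatorname{Re}s>-\beta$.
2. There are distributions $A_{\alpha j}$, supported at $0$ and depending only on $F$, such that
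$$I(f,\varphi;\lambda)=\sum_{\alpha\in\mathcal R(F),\ \alpha\le\beta}\ \sum_{j=0}^{n-1}A_{\alpha j}(\varphi)\lambda^{-\alpha}\log^j\lambda+O(\lambda^{-\beta}).$$
3. $Z_f(\varphi;s)$ is meromorphic for $\operatorname{Re}s>-\beta$. Its poles lie in $-\mathcal R(F)$ and have order at most $n$.

**Theorem B (natural boundary).** Suppose $\kappa(F)<\infty$ and $\varphi(0)\ne0$. For all $f$ in a residual subset of $\mathcal E(F)$, the function $Z_f(\varphi;s)$ is meromorphic for $\operatorname{Re}s>-\kappa(F)$ and continues meromorphically across no point of the line $\operatorname{Re}s=-\kappa(F)$. For these $f$, the integral $I(f,\varphi;\lambda)$ has no finite expansion in powers and logarithms with error $O(\lambda^{-\beta})$, $\beta>\kappa(F)$.

So $\kappa(F)$ is sharp for every Taylor series, in every dimension. Theorem B also answers Questions 2 and 3 of [KN2] for generic functions with the Taylor series considered there. It does not decide them for the particular function of [KN2].

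Let $U_n$ be the set of values $u(g,a)$ at critical points of smooth functions of $n$ variables.

**Theorem C (rationality).** The set $U_n$ is a compact subset of $\mathbb Q$. It contains $U_{n-1}$, and all its accumulation points lie in $U_{n-1}$. The finite values of $\kappa$ in $n$ variables are exactly the elements of $U_{n-1}$.

This is a real oscillatory counterpart of Kollár's accumulation theorem for complex log canonical thresholds [Ko]. For real analytic thresholds in two variables, see [Co].

To compute $\kappa$, call a nonzero $\gamma\in(t\mathbb R[[t]])^n$ a *critical arc* if $\nabla F(\gamma)=0$. Then also $F(\gamma)=0$. Choose $i$ such that $\gamma_i$ has least order, and let $F_\gamma(y)=F(\gamma(t)+y)$, with $y$ restricted to the hyperplane $y_i=0$. This is a series in $n-1$ variables over the real closed field $\mathbb K$ of real Puiseux series. Extrema over $\gamma$ include all such choices of $i$.

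For a series $G$ in $k$ variables over $\mathbb R$ or $\mathbb K$, let $\omega(G)$ be the infimum of $|\nu|=\nu_1+\dots+\nu_k$ over the weights $\nu\in\mathbb Q_{>0}^k$ with the following property. For some polynomial map $\Phi$ fixing $0$, with invertible linear part, every monomial $y^\alpha$ of $G\circ\Phi$ satisfies $\nu\cdot\alpha\ge1$. Thus $1/\omega$ is the order when $k=1$, and Varchenko's height when $k=2$.

**Theorem D (computation).**

1. $\kappa(F)=\infty$ if and only if $F$ has no critical arc. Otherwise $\kappa(F)\ge1/\mu$, where $\mu=\sup_\gamma\operatorname{ord}F_\gamma$. Also $\kappa(F)\ge 1/\operatorname{ord}F$.
2. If $n\le3$, then $\kappa(F)=\inf_\gamma\omega(F_\gamma)$.

For $n=2$ this gives Kamimoto's number $1/\mu_0$ when $\mu_0\geq 2$. For a reduced ternary form whose worst real projective singularity is an ordinary cusp, it gives $\kappa=5/6$, whatever the degree.

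**Corollary E.** If $n\le3$ and $F\ne0$, then $c_0(f)$ is rational and is the same for all $f\in\mathcal E(F)$. For $n=4$ and $F=(x_1^2+x_2^2+x_3^2)^2$, it takes every value in $(1/2,3/4)$.

The neighbourhood in Theorem A may depend on $\beta$. For parts 2 and 3 it can be chosen independently of $\beta$ if $n=2$ or $\kappa(F)=\infty$ (see §7), so Kamimoto's continuation theorem is recovered in full.

We do not resolve the singularities of $f$. Instead we resolve a universal integral on the space of jets. This gives estimates whose constants grow only polynomially near the origin. Several ideas are borrowed: Yomdin's polynomial approximation on small cubes [Yo], the stationary set method [BGZZ], and the study of constructible functions by rectilinearization [CM2].

Throughout, $\theta$ is a smooth cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. We write $\operatorname{d}(p,\Sigma)=\min(1,\operatorname{dist}(p,\Sigma))$.

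## 2. Tools

We use the following published results.

**(T1)** A parametric integral of an integrable semialgebraic function is *constructible*: it is a polynomial in globally subanalytic functions and logarithms of positive globally subanalytic functions [CLR, CM1]. Constructible functions are definable in the o-minimal structure $\mathbb R_{\rm an,exp}$, which has definable choice and analytic cell decomposition [DM]. "Definable" always refers to this structure. In a definable family, subsets of $\mathbb R$ have boundedly many components, and functions of one variable are analytic and monotone on boundedly many pieces.

**(T2)** Let $g_1,\dots,g_k$ be globally subanalytic functions on the interior of a compact box $X\subset\mathbb R^D$. Then $X$ is covered by the images of finitely many maps $\pi:[0,1]^D\to X$, analytic near the closed cube and of generic rank $D$, with the following property. On a dense open set, each $g_i\circ\pi$ is zero or a Laurent monomial times an analytic unit on the closed cube. This standard form of rectilinearization follows by uniformizing the closure of the graph in $X\times(\mathbb{RP}^1)^k$ and then monomializing [BM].

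**(T3)** Let $P\ne0$ be a polynomial with $P(0)=0$, and let $\varphi$ have small support. Then $Z_P$ is meromorphic on $\mathbb C$ with poles of order at most $n$. Also $I(P,\varphi;\lambda)$ has a full asymptotic expansion in the functions $\lambda^{-\alpha}\log^j\lambda$, with $\alpha\in\mathbb Q_{>0}$ and $j<n$, whose coefficients are distributions [At, AGV].

**(T4)** Let $0\ne F\in\mathbb R[[x]]$ with $F(0)=0$.

- There is an identity $b_F(s)F^s=\sum_js^jD_jF^{s+1}$, with $b_F\ne0$ and finitely many differential operators $D_j$ over $\mathbb R[[x]]$ [Bj, Ch. 3].
- A power of $F$ lies in the ideal $(\partial_1F,\dots,\partial_nF)$ [HS, §7.1].

We also use the real Nullstellensatz [Me; Ru, Ch. IV]. If an ideal of $\mathbb R[[x]]$ vanishes on no nonzero real formal arc, then it contains an element $|x|^{2k}+\sum G_l^2$.

**(T5)** Let $g\neq0$ be a polynomial in two variables with $g(0)=0$ and $\nabla g(0)=0$, and let $\beta<\omega(g)$. For amplitudes $\psi$ supported near $0$, we have $I(g+v,\psi;\lambda)=O(\lambda^{-\beta})$, uniformly over real analytic $v$ that are sufficiently small on a fixed complex neighbourhood of $0$ [Va, Kar].

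**Lemma 2.1.** Consider a definable family of bounded functions $R$, each defined on an interval, and fix $l$. There is $C$ such that each $R$ is analytic outside a nonempty set $S$ of at most $C$ points, and
$$|R^{(j)}(t)|\le C\sup|R|\,\operatorname{dist}(t,S)^{-j}\qquad(j\le l).$$

*Proof.* Choose $S$, including any finite endpoints, so that on each complementary interval $R$ is analytic and $R',\dots,R^{(l+1)}$ do not change sign. Then $|R^{(j)}|\ge|R^{(j)}(t)|$ on an interval of length $\operatorname{dist}(t,S)/2$ on one side of $t$. A $j$-th finite difference over this interval is at most $2^j\sup|R|$, which gives the bound. ∎

**Lemma 2.2.** Let $Y$ be a compact box, and let $H$ be bounded, continuous and constructible on $Y\times(0,1]$. Let $e(y)$ be the supremum of the $\beta\geq 0$ such that $H(y',r)=O(r^\beta)$ uniformly for $y'\in Y$ near $y$. Then $e$ takes finitely many values, all in $\mathbb Q\cup\{\infty\}$. Each set $\Sigma=\{e\le\beta\}$ is compact and subanalytic, and for some $C,M$,
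$$|H(y,r)|\le C\operatorname{d}(y,\Sigma)^{-M}r^\beta .$$

*Proof.* Apply (T2) to $r$ and the subanalytic functions occurring in $H$. In a chart $\pi(z)=(y(z),r(z))$, the function $r$ is $z^a$ times a unit. Unless $H\circ\pi=0$, on the open cube we can write
$$H\circ\pi=z^b\sum_\gamma G_\gamma(z)(\log z)^\gamma,\qquad b\in\mathbb Z^D .$$
Here the sum is finite, the $G_\gamma$ are analytic on the closed cube, and no $z_i$ divides all of them.

Fix $i$ and denote the other coordinates by $z'$. As $z_i\to0$,
$$H\circ\pi=z_i^{b_i}\Big(\sum_lB_l(z')\log^lz_i+o(1)\Big).$$
Monomials in $\log z'$ are linearly independent over the functions analytic on the closed cube. Hence $B_l\equiv0$ if and only if $z_i$ divides every $G_\gamma$ with $\gamma_i=l$. In particular, for a dense set of $z'$,
$$\liminf_{z_i\to0}z_i^{-b_i}|H\circ\pi|>0.\tag{2.1}$$
Since $H$ is bounded, $b_i\ge0$. For the same reason, if $b_i=0$ then $z_i$ divides every $G_\gamma$ with $\gamma_i>0$. Therefore, for some $L$,
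$$|H\circ\pi|\le C\prod_{i:\,a_i>0}z_i^{b_i}(1+|\log z_i|)^L.\tag{2.2}$$

Let $\Sigma'_\beta$ be the union of the compact subanalytic sets $y(\{z_i=0\})$, over all charts and all $i$ with $a_i>0$ and $b_i/a_i\le\beta$. For such $i$ we have $\operatorname{d}(y(z),\Sigma'_\beta)\le Cz_i$. So (2.2) and continuity give the asserted estimate with $\Sigma'_\beta$ in place of $\Sigma$.

Together with (2.1), this shows that $e(y)$ is the least ratio $b_i/a_i$ among the faces whose image contains $y$, or $\infty$ if there is no such face. Thus $\Sigma=\Sigma'_\beta$, and all assertions follow. ∎

**Lemma 2.3.** Let $0\ne a_j\to0$. Let $p_j$ be polynomials of bounded degree whose coefficients are $O(|a_j|^L)$ for every $L$. After passing to a subsequence, there is a smooth $v$, flat at $0$, that equals $p_j(x-a_j)$ near each $a_j$.

*Proof.* Arrange $|a_{j+1}|<|a_j|/4$ and take $v=\sum_j\theta(4(x-a_j)/|a_j|)\,p_j(x-a_j)$. ∎

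## 3. The uniform index and finite jets

In this section $n\ge1$. We begin with four elementary properties.

**(U1)** The index is unchanged by changes of coordinates, by adding a constant to $g$, and by multiplying $g$ by a nonzero constant. If $\beta<u(g,a)$, then $u(g+v,a')\ge\beta$ for $a'$ near $a$ and $v$ small in a suitable $C^k$.

**(U2)** At regular points $u=\infty$. At critical points $u\le n/2$, because a small quadratic perturbation makes the point nondegenerate.

**(U3)** If $\Pi$ is a hyperplane through $a$, then $u(g,a)\ge u(g|_\Pi,a)$, by Fubini's theorem.

**(U4)** If a derivative of $g$ of order between $1$ and $k$ is nonzero at $a$, then $u(g,a)\ge1/k$, by van der Corput's lemma. If $g(a)=0$, then $\min(u(g,a),1)\le c_a(g)$. To see the latter, majorize the indicator of $\{|g|\le\epsilon\}$ by a Schwartz function of $g/\epsilon$ and use Fourier inversion.

In particular, $U_1=\{0\}\cup\{1/k:k\ge2\}$.

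**Lemma 3.1.** Let $\chi_0\in C_c^\infty$, and suppose $|I(g+v,\chi_0;\lambda)|\le C\lambda^{-\beta}$ whenever $\|v\|_{C^k}<2\delta$. Then there is $\delta'>0$ such that, for $\|v\|_{C^k}<\delta$,
$$|I(g+v,\psi\chi_0;\lambda)|\le C\lambda^{-\beta}\int|\hat\psi|+C\int_{|\xi|>\delta'\lambda}|\hat\psi| .$$
In particular, $u(g,a)\ge\beta$ wherever $\chi_0(a)\ne0$.

*Proof.* The integral equals $(2\pi)^{-n}\int\hat\psi(\xi)\,I(g+v+\xi\cdot x/\lambda,\chi_0;\lambda)\,d\xi$. For $|\xi|\le\delta'\lambda$ the linear term, cut off outside $\operatorname{supp}\chi_0$, is an allowed perturbation. ∎

Let $\chi_1$ be the $(3n+3)$-fold convolution of $\mathbf 1_{[-1/2,1/2]}$. Put $\chi(x)=\prod\chi_1(x_i)$ and $w=\chi_1^{(2n)}$. These functions are compactly supported, piecewise polynomial and Lipschitz. Beyond that, we use only
$$\sum_{a\in\mathbb Z^n}\chi(x-a)=1,\qquad\int|\hat\chi|(1+|\xi|)^{2n}d\xi<\infty,$$
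$$\hat w(1)\ne0,\qquad|\hat w(\tau)|\le C\min(|\tau|^{2n},|\tau|^{-2}),$$
and $\chi\in C^{3n+1}$. So the same $\chi_1$ and $w$ may also be used in fewer variables.

**Lemma 3.2.** Let $\beta<\min(u(g,a),n)$ and $m\ge4$. For $v$ small in a suitable $C^k$, for $\psi$ supported near $a$, and for all $c\in\mathbb R$ and $0<r\le1$,
$$\Big|\int w\Big(\frac{g+v-c}{r^m}\Big)\psi\,dx\Big|\le Cr^{m\beta}\int|\hat\psi(\xi)|(1+r|\xi|)^{2n}d\xi .$$

*Proof.* Normalize the last integral to be $1$. Apply Lemma 3.1 with $\chi_0=1$ near $a$. For $|\lambda|\ge r^{-2}$ it gives
$$|I(g+v,\psi;\lambda)|\le C|\lambda|^{-\beta}+C(r|\lambda|)^{-2n}\le C|\lambda|^{-\beta}.$$
Now insert $w(t)=(2\pi)^{-1}\int\hat w(\tau)e^{i\tau t}d\tau$. The range $|\tau|\ge r^{m-2}$ contributes $O(r^{m\beta})$. The remaining range contributes $O(r^{(m-2)(2n+1)})=O(r^{mn})$. ∎

For an integer $m\ge4$, put $N=(n+1)m$. Let $\mathcal P_N$ be the space of polynomials of degree at most $N$ without constant term, with the Euclidean norm on coefficients. Let $j^Ng(a)\in\mathcal P_N$ be the Taylor polynomial of $g(a+x)-g(a)$. Define
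$$H_m(p,c,r)=\int w\Big(\frac{p(x)-c}{r^m}\Big)\chi(x/r)\,dx\qquad(p\in\mathcal P_N,\ c\in\mathbb R,\ 0<r\le1).$$
This function is continuous, and it is constructible by (T1). Let $e_m(p)$ be the supremum of the $\beta\in[0,n]$ such that $H_m(q,c,r)=O(r^{m\beta})$, uniformly for $q$ near $p$ and $c\in\mathbb R$.

In the next two statements, $\psi\in C^{3n+1}$ is supported in a fixed ball and $h$ ranges over a bounded subset of $C^{N+1}_{\rm loc}$. We write $\chi_{a,r}(x)=\chi((x-a)/r)$.

**Lemma 3.3.** For $r=\lambda^{-1/m}$,
$$|I(h,\psi\chi_{a,r};\lambda)|\le C\|\psi\|_{C^{3n+1}}\Big(\lambda^{-n}+\sup_{\|p-j^Nh(a)\|\le\lambda^{-1/2}}\ \sup_c|H_m(p,c,r)|\Big).$$

*Proof.* Replacing $h$ by its Taylor polynomial at $a$ costs $O(\lambda r^{N+1})=O(\lambda^{-n})$. Expand $\psi$ as in Lemma 3.1. The frequencies $|\xi|>\lambda^{1/2}$ cost $O(\lambda^{-n}\|\psi\|_{C^{3n+1}})$. The other frequencies change the jet by at most $\lambda^{-1/2}$.

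It remains to bound $I(p,\chi_{0,r};\lambda)$. We have
$$\hat w(1)\,I(p,\chi_{0,r};\lambda)=\lambda\int e^{i\lambda c}H_m(p,c,r)\,dc .$$
Integration by parts bounds the right side by the total variation of $H_m$ in $c$. By (T1) there are boundedly many intervals of monotonicity, so this variation is at most $C\sup_c|H_m|$. ∎

**Proposition 3.4.** Let $0\le\beta<n$ and $\Sigma_m(\beta)=\{p:\|p\|\le2,\ e_m(p)\le\beta\}$.

(a) On $\|p\|\le2$, the function $e_m$ takes finitely many values, all rational. The set $\Sigma_m(\beta)$ is compact and subanalytic.

(b) For every smooth germ $g$ at $a$,
$$e_m(j^Ng(a))-n/m\le\min(u(g,a),n)\le e_m(j^Ng(a)).$$
In particular, $u(g,a)$ depends only on the Taylor series of $g$ at $a$.

(c) There is $M\ge 1$ with the following property. If $\|j^Nh\|\le1/2$ and $\operatorname{d}(j^Nh,\Sigma_m(\beta))\ge\sigma>0$ on $\operatorname{supp}\psi$, then
$$|I(h,\psi;\lambda)|\le C\sigma^{-M}\lambda^{-\beta+n/m}\|\psi\|_{C^{3n+1}} .$$

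*Proof.* (a) For bounded $p$, the function $H_m$ vanishes when $|c|$ is large. Apply Lemma 2.2 on a large box in the variables $(p,c)$. By compactness, $e_m(p)=\min(n,\min_ce(p,c)/m)$. Projecting along $c$ gives (a), and also
$$|H_m(p,c,r)|\le C\operatorname{d}(p,\Sigma_m(\beta))^{-M}r^{m\beta}\qquad(\|p\|\le1).\tag{3.1}$$

(b) For the first inequality, sum Lemma 3.3 over the $O(\lambda^{n/m})$ relevant points of $r\mathbb Z^n$.

For the second, take $a=0$, $g(0)=0$ and $p=j^Ng(0)$. Apply Lemma 3.2 with $v=\theta\cdot(q-p)$ and $\psi=\chi_{0,r}$, for small $r$. Since $g+v-q=O(|x|^{N+1})$, the integral in that lemma differs from $H_m(q,c,r)$ by $O(r^{N+1-m})=O(r^{mn})$.

(c) Let $r=\lambda^{-1/m}$. If $r/\sigma$ is below a small constant, every $p$ occurring in Lemma 3.3 has $\|p\|\le1$ and $\operatorname{d}(p,\Sigma_m(\beta))\ge\sigma/2$. We then sum over the grid using (3.1). Otherwise $\lambda\le C\sigma^{-m}$, and the trivial bound suffices once $M\ge mn$. ∎

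**Remark 3.5.** Suppose $g$ is a polynomial. The proof of the second inequality in (b) uses the decay estimate only for one amplitude $\chi_0$, and only for perturbations that are polynomials of degree at most $N$ on its support. Letting $m\to\infty$, we see that uniform decay $\lambda^{-\beta}$ under small polynomial perturbations of each fixed degree implies $u(g,a)\ge\min(\beta,n)$.

## 4. Proof of Theorem A

Write $\kappa=\kappa(F)$. By (U2), either $\kappa\le n/2$ or $\kappa=\infty$.

**Lemma 4.1.** Let $f\in\mathcal E(F)$. If $\kappa=\infty$, then $|\nabla f(x)|\ge|x|^L$ near $0$, for some $L$. If $\beta<\kappa<\infty$, then for each $m$ there is $L$ such that $\operatorname{d}(j^Nf(x),\Sigma_m(\beta))\ge|x|^L$ near $0$.

*Proof.* Otherwise the left side is less than $|a_j|^j$ along some sequence $0\ne a_j\to0$. By Lemma 2.3, after a flat change of $f$ it vanishes along a subsequence. Then $u(f,a_j)\le n/2$ in the first case, and $u(f,a_j)\le\beta$ in the second, by Proposition 3.4(b). Both contradict the definition of $\kappa$. ∎

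**Lemma 4.2.** Let $\beta_1<\kappa$. There are $K_0$ and $M$ with the following property. If $g$ is smooth and agrees with $F$ to order $K_0$, then there are a neighbourhood $V$ of $0$ and a constant $C$ such that
$$|I(g,\psi;\lambda)|\le C\rho^{-M}\lambda^{-\beta_1}\|\psi\|_{C^M}$$
whenever $0<\rho\le1$ and $\operatorname{supp}\psi\subset V\cap\{|x|\ge\rho\}$.

*Proof.* The inequalities of Lemma 4.1 pass from $f$ to $g$, with the same $L$ and a factor $1/2$, once $K_0$ is large. If $\kappa=\infty$, integrate by parts.

Otherwise choose $m$ with $\beta_1+n/m<\kappa$. Multiply $F$ by a constant so that its $N$-jet has norm less than $1/2$. Then apply Lemma 4.1 and Proposition 3.4(c) to $\Sigma_m(\beta_1+n/m)$, with $\sigma=\rho^L/2$. ∎

The essential point is that $M$ does not depend on $g$.

**Comparison with $P$.** We may increase $\beta$, so assume it is irrational. Fix $\beta<\beta_1<\kappa$. Put $\eta=(\beta_1-\beta)/2M$ and $\rho=\lambda^{-\eta}$, and let $\varphi_\rho=\varphi\,\theta(\cdot/\rho)$.

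By Lemma 4.2, the amplitude $\varphi-\varphi_\rho$ contributes $O(\rho^{-2M}\lambda^{-\beta_1})=O(\lambda^{-\beta})$ for both phases $f$ and $P$. With amplitude $\varphi_\rho$, the two integrals differ by $O(\lambda\rho^K)$. Taking $K\ge\max(K_0,(1+\beta)/\eta)$ gives
$$I(f,\varphi;\lambda)-I(P,\varphi;\lambda)=O(\lambda^{-\beta}).$$

By (T3) it follows that $I(f,\varphi;\lambda)=\mathcal A(\varphi)+O(\lambda^{-\beta})$. Here $\mathcal A(\varphi)$ is a finite sum of terms $A_{\alpha j}(\varphi)\lambda^{-\alpha}\log^j\lambda$, with $\alpha\in\mathbb Q\cap(0,\beta)$ and $j<n$. The $A_{\alpha j}$ are supported at $0$ by Lemma 4.2. They depend only on $F$, by uniqueness of such expansions.

**The exponents.** Realize the coefficients of the operators $D_j$ in (T4) by smooth functions, and put $\Theta=\lambda\partial_\lambda$. Then
$$b_F(\Theta)e^{i\lambda f}-\sum_j\Theta^jD_j(fe^{i\lambda f})=e^{i\lambda f}\sum_lB_l(x)\lambda^l,\tag{4.1}$$
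with finitely many smooth $B_l$. For each integer $s\ge0$, the coefficient of $\lambda^s$ on the left is flat, by (T4). Hence every $B_l$ is flat.

Fix a nonzero $\zeta\in C_c^\infty(1,2)$ with $\zeta\geq0$. Integrate (4.1) against $\varphi_\rho(x)\zeta(\lambda/\Lambda)\,dx\,d\lambda/\lambda$, where now $\rho=\Lambda^{-\eta'}$. The right side decays faster than any power of $\Lambda$.

On the left, move $\Theta$ onto $\zeta$ and $D_j$ onto the amplitude. If $\eta'>0$ is small, Lemma 4.2 lets us replace $\varphi_\rho$ by $\varphi$ with error $O(\Lambda^{-\beta})$. Replacing each integral by its expansion $\mathcal A$ causes an error of the same order.

A finite combination of terms $\lambda^{-\alpha}\log^j\lambda$ with $\alpha<\beta$ vanishes if its averages are $O(\Lambda^{-\beta})$. Therefore
$$b_F(\Theta)\mathcal A(\varphi)=\sum_j\Theta^j\mathcal A(fD_j^*\varphi).$$
Apply the same averaging to $I(f,f\psi;\lambda)=-i\partial_\lambda I(f,\psi;\lambda)$. It shows that if $\alpha$ occurs in $\mathcal A(f\psi)$, then $\alpha-1$ occurs in $\mathcal A(\psi)$.

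Consequently, if $\alpha$ occurs for some amplitude and $b_F(-\alpha)\ne0$, then $\alpha-1$ also occurs for some amplitude. All exponents are positive, so this descent ends. Thus $\alpha\in\mathcal R(F)$.

**The zeta function.** For $\operatorname{Re}s>0$,
$$t_+^s=\frac{\Gamma(s+1)}{2\pi i}\int z^{-s-1}e^{zt}dz,$$
where the contour is the imaginary axis, indented along the right unit semicircle. Hence
$$\frac{2\pi}{\Gamma(s+1)}\int f_+^s\varphi\,dx=\int_{|\lambda|\ge1}(i\lambda)^{-s-1}I(f,\varphi;\lambda)\,d\lambda+\text{an entire function}.\tag{4.2}$$
Apply this to $\pm f$ and $\pm P$. An error $O(|\lambda|^{-\beta})$ contributes a function holomorphic for $\operatorname{Re}s>-\beta$. A term with exponent $\alpha$ contributes at most a pole at $-\alpha$. This proves the remaining assertions, with the bound on the pole orders coming from part 1 and (T3). ∎

## 5. Proof of Theorem B

We first convert regularity of a push-forward measure into Fourier decay. Fix a Schwartz function $W$ with $\hat W\in C_c^\infty(\mathbb R\setminus\{0\})$ and $\int W(t)e^{it}dt=1$.

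**Lemma 5.1.** Fix $\psi\in C_c^\infty$ and $\epsilon,A>0$. Put $T(c)=\int W(\lambda(c-h))\psi\,dx$. There is $k$ such that, uniformly for $h$ in bounded subsets of $C^k_{\rm loc}$,
$$|I(h,\psi;\lambda)|\le C\lambda^\epsilon\sup_c|T(c)|+C\lambda^{-A}.$$

*Proof.* We have $I(h,\psi;\lambda)=\lambda\int e^{i\lambda c}T(c)\,dc$. The values of $c$ outside a fixed bounded interval contribute $O(\lambda^{-A})$. So it suffices to prove that $T=O(\lambda^{-A-1})$ outside a set of measure $O(\lambda^{\epsilon-1})$.

Put $\eta=\epsilon/(n+1)$. Cover $\operatorname{supp}\psi$ by $O(\lambda^{n\eta})$ disjoint cubes $Q$ of side $\lambda^{-\eta}$. On each cube replace $h,\psi$ by Taylor polynomials $h_Q,\psi_Q$ of a fixed large degree. This changes $T$ by $O(\lambda^{-A-1})$. The contribution of $Q$ becomes
$$T_Q(c)=\lambda\int W'(\lambda(c-t))R_Q(t)\,dt,\qquad R_Q(t)=\int_{Q\cap\{h_Q\le t\}}\psi_Q\,dx .$$
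The $R_Q$ are uniformly bounded, and by (T1) they belong to one definable family. Let $S_Q$ be the sets given by Lemma 2.1 for a large $l$.

Suppose $\operatorname{dist}(c,S_Q)\ge\Delta:=\lambda^{\eta-1}$. Then $R_Q(t)$ differs from its Taylor polynomial of degree $l-1$ at $c$ by at most $C(|t-c|/\Delta)^l$, for all $t$. For $|t-c|\le\Delta/2$ this is Taylor's theorem. For the other $t$ it follows by bounding each term.

All moments of $W'$ vanish, so $T_Q(c)=O(\lambda^{-\eta l})$. The excluded values of $c$, over all $Q$, have measure $O(\lambda^{n\eta}\Delta)=O(\lambda^{\epsilon-1})$. Take $l$ large and sum over $Q$. ∎

**Meromorphy up to the line.** By Sard's theorem, the condition $(f,\nabla f)\ne0$ on a given compact annulus is open and dense in $\mathcal E(F)$. So for a residual set of $f$, the zero set is nonsingular away from the origin. For these $f$, Theorem A and a partition of unity show that $Z_f(\varphi;s)$ is meromorphic for $\operatorname{Re}s>-\kappa$, with only real poles.

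**Reduction to a closed set.** Let $\beta_1>\kappa$ be rational. Let $J$ be a bounded open interval with rational endpoints and $0\notin\overline J$. Put
$$\Omega=\{s:-\beta_1<\operatorname{Re}s<1,\ \operatorname{Im}s\in J\}.$$
For an integer $R$, let $\mathcal X$ be the set of $f\in\mathcal E(F)$ for which $Z_f(\varphi;\cdot)$ extends holomorphically to $\Omega$ with modulus at most $R$. This set is closed, by Montel's theorem and the continuity of $f\mapsto Z_f(\varphi;s)$ for $\operatorname{Re}s>0$.

If $f$ is as in the previous step and $Z_f$ continues across some point of the line, then $f$ lies in one of these countably many sets. It therefore suffices to show that $\mathcal X$ has empty interior. Suppose instead that $f_0$ is an interior point, and fix $\kappa<\beta<\beta_2<\beta_1$.

**Choice of a point.** There are $f\in\mathcal E(F)$ and critical points $0\ne a_j\to0$ with $u(f,a_j)<\beta$. By (T4), a power of $f$ is a combination of its partial derivatives plus a flat function. So $f(a_j)=O(|a_j|^L)$ for every $L$. By Lemma 2.3 we may assume $f(a_j)=0$.

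The functions $f_0+\theta(\cdot/\rho)(f-f_0)$ tend to $f_0$ as $\rho\to0$. So we may also assume that $f$ is interior to $\mathcal X$. We thus obtain a point $a\ne0$ with
$$f(a)=0,\qquad\varphi(a)\ne0,\qquad u(f,a)<\beta.\tag{5.1}$$

**Localization by a diffeomorphism.** Let $\theta_a$ be a cutoff that equals $1$ on a ball $B$ about $a$ and vanishes near $0$. There are $k$ and $\delta>0$ with the following property. If $\|v\|_{C^k}\le\delta$ and $|c|\le4\delta$, then $f+\theta_a(v-c)$ lies in $\mathcal X$. So does its composition with $\Phi^{-1}$, for every diffeomorphism $\Phi$ supported in $B$ and sufficiently close to the identity.

Choose such a $\Phi$, supported where $|f|<\delta$, with $\Phi(a)=a$ and $\det D\Phi(a)\ne1$. Put
$$\psi=(\varphi\circ\Phi)\det D\Phi-\varphi .$$
Then $\psi(a)\ne0$. Subtracting the two zeta functions shows that
$$G(c,s)=\int|f+v-c|^s\psi\,dx$$
extends holomorphically to $\Omega$, with $|G|\le2R$, for $|c|\le4\delta$. The extension is continuous in $c$, by Vitali's theorem.

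**Decay at $a$.** Let $\varrho$ be the push-forward of $\psi\,dx$ under $f+v$. It is supported in $[-2\delta,2\delta]$, so $G(c,\cdot)$ is entire for $|c|\ge4\delta$. The identity $G(\cdot,s)=|t|^s*\varrho$ continues to $\Omega$ as an identity of distributions. Fix $s_0\in\Omega$ with $\operatorname{Re}s_0=-\beta_2$. We obtain $\||t|^{s_0}*\varrho\|_\infty\le C$, uniformly in $v$.

Since $s_0$ is not real, the Fourier transform of $|t|^{s_0}$ is a nonzero multiple of $|\tau|^{-s_0-1}$. Hence $W=|t|^{s_0}*W_1$ for some Schwartz function $W_1$. By scaling,
$$\|W(\lambda\,\cdot)*\varrho\|_\infty=\big\|\lambda^{s_0+1}W_1(\lambda\,\cdot)*(|t|^{s_0}*\varrho)\big\|_\infty\le C\lambda^{-\beta_2}.$$
Lemma 5.1 now gives $|I(f+v,\psi;\lambda)|\le C\lambda^{-\beta}$ for all $v$ small in a suitable $C^{k'}$. By Lemma 3.1, $u(f,a)\ge\beta$. This contradicts (5.1).

Finally, by (4.2), an expansion of $I$ beyond order $\kappa$ would continue $Z_f$ across the line. ∎

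## 6. Proof of Theorem C

Write $x=(t,y)\in\mathbb R\times\mathbb R^{n-1}$. The first lemma is a converse to (U3) along a curve.

**Lemma 6.1.** Let $J$ be an open interval, and let $g$ be smooth near $J\times\{0\}$, with $g(t,0)=0$. Suppose each Taylor coefficient of $g(t,\cdot)$ at $0$ is definable in $t$. If $u(g(t,\cdot),0)\le b<\infty$ for all $t\in J$, then $u(g,(t,0))\le b$ for all $t\in J$.

*Proof.* By (U2) we may assume $b\le(n-1)/2$. Suppose that
$$b<b'<\beta<\min(u(g,(t_0,0)),\,n-1).$$
We use $H_m$ and $e_m$ in $n-1$ variables, so that $N=nm$, with the functions $w,\chi_1$ chosen for $n$ variables. Let $p_t$ be the $N$-jet of $g(t,\cdot)$ at $0$. For large $m$, Proposition 3.4(b) gives $e_m(p_t)<b'$ for all $t$.

Fix a small interval $J_0$ about $t_0$. Let $T_{\sigma,r}$ be the set of $t\in J_0$ for which there is $(q,c)$ with
$$\|q-p_t\|+|c|<\sigma,\qquad|H_m(q,c,r)|>r^{mb'}.$$
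Fix $t$ and $\sigma$. Since $e_m(p_t)<b'$, and $H_m\ne0$ forces $c=O(r)$, we have $t\in T_{\sigma,r}$ for arbitrarily small $r$. By o-minimality this holds for all small $r$. Hence $|T_{\sigma,r}|\ge|J_0|/2$ for $r<r(\sigma)$.

Choose $(q_t,c_t)$ definably in $(t,\sigma,r)$. By (T1) and Lemma 2.1, the set $T_{\sigma,r}$ contains an interval $J_1$ of fixed length on which $H_m(q_t,c_t,r)$ has constant sign and $t\mapsto(q_t-p_t,c_t)$ is analytic, with $C^k$ norm at most $C\sigma$. Here $k$ comes from Lemma 3.2 for $g$ at $(t_0,0)$. Neither the length nor $C$ depends on $\sigma$ or $r$.

Let $\theta_1,\theta_2\ge0$ be translates of fixed bump functions, supported in $J_1$, with $\theta_1=1$ on $\operatorname{supp}\theta_2$. Put
$$v=\theta_1(t)\theta(y)\big(q_t(y)-p_t(y)-c_t\big),\qquad\psi=\theta_2(t)\chi(y/r).$$
Fix $\sigma$ small. Lemma 3.2 bounds $\int w((g+v)/r^m)\psi\,dx$ by $Cr^{m\beta}$. But this integral equals
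$$\int\theta_2(t)H_m(q_t,c_t,r)\,dt+O(r^{N+1-m}),$$
whose modulus is at least $r^{mb'}/C$ for small $r$. This is a contradiction. ∎

Let $b=u(g,0)\in U_{n-1}$, with $g(0)=0$, and put $f(t,y)=g(y)$. By (U3) and Lemma 6.1, $u(f,(t,0))=b$ for all $t$. Thus $U_{n-1}\subset U_n$, and the Taylor series $F$ of $f$ has $\kappa(F)\le b$. Every member of $\mathcal E(F)$ has index $b$ at $0$, so $\kappa(F)\ge b$ by (U1). Hence every element of $U_{n-1}$ is a value of $\kappa$.

We now argue by induction, starting from $U_1$. Assume that $U_{n-1}$ is a compact subset of $\mathbb Q$, and fix $b\in[0,n/2]\setminus U_{n-1}$. Choose $0<\delta<1$ with
$$[b-3\delta,b+3\delta]\subset(0,n)\setminus U_{n-1}.$$
Choose $m$ with $n/m<\delta$, let $N=(n+1)m$, and put
$$\Sigma^+=\Sigma_m(b+3\delta),\qquad\Sigma^-=\Sigma_m(b-2\delta).$$
The next lemma says that critical points with index near $b$ are isolated in a quantitative sense.

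**Lemma 6.2.** For each $K$ there is $C$ with the following property. For every polynomial $P$ of degree at most $K$ and all $\sigma,\tau\in(0,1]$, the set
$$E(P,\sigma,\tau)=\{|x|\le1:\ \|j^NP(x)\|\le1,\ \operatorname{d}(j^NP(x),\Sigma^+)<\sigma,\ \operatorname{d}(j^NP(x),\Sigma^-)\ge\tau\}$$
is covered by at most $C$ cubes of side $C(\sigma/\tau)^{1/N}$.

*Proof.* Each coordinate projection of this set is a union of boundedly many points and intervals. So it suffices to show that if the projection to the $t$-axis contains an interval of length $\ell$, then $\tau\le C\sigma\ell^{-N}$.

On this interval choose points $\gamma(t)=(t,\zeta(t))\in E(P,\sigma,\tau)$ and jets $q_t\in\Sigma^+$, definably in all parameters, such that $D_t=q_t-j^NP(\gamma(t))$ has norm less than $\sigma$. By Lemma 2.1 there is a subinterval on which these choices are analytic and
$$|\zeta^{(j)}|\le C\ell^{-j},\qquad\|\partial_t^jD_t\|\le C\sigma\ell^{-j}\qquad(j\le N).$$

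Any germ with jet $q_t$ has index at most $b+3\delta$. In particular $q_t$ has no linear term, so $\nabla P(\gamma(t))=-\nabla D_t(0)$. It follows that $|\partial_t^j(P\circ\gamma)|\le C\sigma\ell^{-j}$ for $1\le j\le N$. Define
$$g(t,y)=P(t,y)-P(\gamma(t))+D_t(0,y-\zeta(t)).$$
Then $g$ vanishes along $\gamma$, and the bounds above give
$$\|j^Ng(\gamma(t))-j^NP(\gamma(t))\|\le C\sigma\ell^{-N}.\tag{6.1}$$

The germ of $g(t,\cdot)$ at $\zeta(t)$ is a hyperplane restriction of a germ with jet $q_t$. By (U3) its index is at most $b+3\delta$. This index belongs to $U_{n-1}$, so it is less than $b-3\delta$.

Straighten $\gamma$ and apply Lemma 6.1. We get $u(g,\gamma(t))\le b-3\delta$, and hence $e_m(j^Ng(\gamma(t)))\le b-2\delta$. If the right side of (6.1) were less than $\tau$, this jet would have norm at most $2$ and would lie in $\Sigma^-$. That contradicts $\gamma(t)\in E(P,\sigma,\tau)$. ∎

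**The set $U_n$ is finite and rational near $b$.** Let $M$ be the exponent of Proposition 3.4(c) for $\Sigma^+$. Choose $m'\ge m$ with $(NM+3n+1)/m'<\delta$, and put $N'=(n+1)m'$.

Let $g$ satisfy $|u(g,0)-b|<\delta$. Multiply it by a constant so that $\|j^{N'}g(0)\|<1/2$. We claim that
$$u(g,0)=e_{m'}(j^{N'}g(0)).\tag{6.2}$$
If not, choose $\beta$ with $u(g,0)<\beta<\min(e_{m'}(j^{N'}g(0)),\,b+\delta)$.

We have $j^Ng(0)\notin\Sigma^-$. So there are $\tau>0$ and a small ball $B$ about $0$ such that $\|j^Nh\|\le1/2$ and $\operatorname{d}(j^Nh,\Sigma^-)\ge2\tau$ on $B$, for all small perturbations $h$ of $g$. For large $\lambda$ put
$$\rho=\lambda^{-1/m'},\qquad\sigma=\rho^N,\qquad E_h=\{x\in B:\operatorname{d}(j^Nh(x),\Sigma^+)<\sigma\}.$$

Fix $\eta>0$, and cover $B$ by $O(\lambda^{n\eta})$ cubes of side $\lambda^{-\eta}$. Require $h-g$ to be small in $C^k$, with $k$ large in terms of $\eta$. On each cube, a Taylor polynomial $P$ of fixed large degree then satisfies $\|j^Nh-j^NP\|=O(\lambda^{-1})$. The part of $E_h$ in that cube therefore lies in $E(P,2\sigma,\tau)$. By Lemma 6.2, $E_h$ is covered by $O(\lambda^{n\eta})$ cubes of side $\rho$.

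Decompose an amplitude $\psi\in C_c^\infty(B)$, with $\|\psi\|_{C^{3n+1}}\le1$, using the functions $\chi_{a,\rho}$, $a\in\rho\mathbb Z^n$. Only $O(\lambda^{n\eta})$ pieces have support meeting $E_h$. If $B$ and $h-g$ are small enough, each contributes $O(\lambda^{-\beta})$, by Lemma 3.3 with $m'$.

The sum of the other pieces has $C^{3n+1}$ norm $O(\rho^{-3n-1})$. By Proposition 3.4(c), it contributes
$$O\big(\rho^{-NM-3n-1}\lambda^{-b-3\delta+n/m}\big)=O(\lambda^{-b-\delta}).$$
Thus $u(g,0)\ge\beta-n\eta$ for every $\eta>0$. This contradiction proves (6.2).

By Proposition 3.4(a), $U_n\cap(b-\delta,b+\delta)$ is a finite set of rationals. Since $U_{n-1}\subset U_n\subset[0,n/2]$, all the assertions about $U_n$ follow.

**The number $b$ is not a value of $\kappa$.** Suppose $\kappa(F)=b$. Normalize $F$ so that its $N$-jet has norm less than $1/2$. There are $f\in\mathcal E(F)$ and $0\ne a_j\to0$ with $u(f,a_j)<b+\delta$, so that $j^Nf(a_j)\in\Sigma^+$. By Lemma 4.1, $\operatorname{d}(j^Nf(x),\Sigma^-)\ge|x|^L$ near $0$.

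For a Taylor polynomial $P$ of high order, the subanalytic set
$$S=\{x:\operatorname{d}(j^NP(x),\Sigma^+)<|x|^{L+2N}\}$$
contains $a_j$ for all large $j$. It therefore meets every small sphere about $0$. However, for small $\rho$,
$$S\cap\{\rho\le|x|\le2\rho\}\subset E\big(P,(2\rho)^{L+2N},\rho^L/2\big).$$
By Lemma 6.2 this set is covered by $O(1)$ cubes of side $O(\rho^2)$. Such cubes cannot meet all the spheres with radii in $[\rho,2\rho]$. ∎

## 7. Proofs of Theorem D and Corollary E

**Lemma 7.1.** Let $g:\mathbb R^n\to\mathbb R^D$ be smooth, with Taylor series $G$. Let $S\subset\mathbb R^D$ be closed and semialgebraic. If $g(a_j)\in S$ for a sequence $0\ne a_j\to0$, then $G(\gamma)\in S(\mathbb K)$ for some nonzero formal arc $\gamma$.

*Proof.* The set $S$ is a finite union of sets $\{p_1\ge0,\dots,p_l\ge0\}$. Passing to a subsequence, we may assume it is one of them. Discard the $p_i$ that are positive at $g(0)$, and consider the ideal
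$$(p_i(G(x))-z_i^2)_i\subset\mathbb R[[x,z]].$$
A nonzero arc on which this ideal vanishes has $x\ne0$, and gives the required $\gamma$.

If there is no such arc, then by (T4) the ideal contains $|(x,z)|^{2k}$ plus a sum of squares. Realize this identity smoothly, up to a flat error. Evaluate it at $x=a_j$ and $z_i=p_i(g(a_j))^{1/2}=O(|a_j|^{1/2})$. This gives $|a_j|^{2k}=O(|a_j|^L)$ for every $L$, which is absurd. ∎

**Proof of Theorem D(1).** If $\kappa<\infty$, some $f\in\mathcal E(F)$ has critical points accumulating at $0$, and Lemma 7.1 gives a critical arc. Conversely, realize a critical arc by a smooth curve. Then $\nabla f$ is flat along it, and Lemma 2.3 produces critical points accumulating at $0$.

Suppose a critical arc exists and $\mu<\infty$. If $j^\mu f$ vanished at points $0\ne a_j\to0$, Lemma 7.1 would give a critical arc with $\operatorname{ord}F_\gamma>\mu$. Hence (U4) gives $u(f,a)\ge1/\mu$ on a punctured neighbourhood of $0$. The bound by $\operatorname{ord}F$ also follows from (U4). ∎

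By a partition of unity, parts 2 and 3 of Theorem A therefore hold on one neighbourhood for all $\beta<1/\mu$. If $\kappa=\infty$, they hold on one neighbourhood for all $\beta$, since the critical point is then isolated.

**Proof of Theorem D(2).** Put $k=n-1\le2$ and $\kappa'=\inf_\gamma\omega(F_\gamma)$. We may assume that a critical arc exists. Then $\kappa\le1$, by Theorem C and (U2).

*Step 1.* Let $g$ be a smooth germ in $k$ variables with $g(0)=0$ and $\nabla g(0)=0$. Writing $\omega(g)$ for $\omega$ of its Taylor series, we claim that
$$u(g,0)=\omega(g).\tag{7.1}$$
For admissible $\Phi$ and $\nu$, we have $|g\circ\Phi|\le C\epsilon$ on the box $|y_i|\le\epsilon^{\nu_i}$. So (U2) and (U4) give $u\le c_0\le\omega$.

For polynomials, the reverse inequality follows from (U4) if $k=1$, and from (T5) and Remark 3.5 if $k=2$. The general case follows by truncation. Indeed, $u(j^Ng(0),0)\to u(g,0)$ by Proposition 3.4(b). Also $|\omega(j^Ng(0))-\omega(g)|\le k/N$, as one sees by adding $1/N$ to each weight.

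*Step 2: $\kappa'\le\kappa$.* Let $S_N(b)$ be the set of polynomials in $k$ variables, of degree at most $N$ and without constant or linear term, that admit weights $\nu\in(N^{-1}\mathbb Z_{>0})^k$ with $|\nu|\le b$. Only the $N$-jet of $\Phi$ matters, so this set is semialgebraic. Rounding weights upward and using (7.1) and (U1), we get
$$\overline{S_N(b)}\subset\{\omega\le b\}\subset S_N(b+3/N)$$
in this space of polynomials.

Let $b>\kappa$. Choose $f\in\mathcal E(F)$ and critical points $0\ne a_j\to0$ with $u(f,a_j)<b$. We may assume that the first coordinate of each $a_j$ is the largest in modulus. By (U3) and (7.1), the $N$-jet at $a_j$ of the restriction of $f$ to the hyperplane $x_1=\text{const}$ lies in $S_N(b+3/N)$.

Lemma 7.1 now gives a critical arc $\gamma$, with $\gamma_1$ of least order, such that the $N$-jet of $F_\gamma$ lies in $\overline{S_N(b+3/N)}(\mathbb K)$. By Tarski's transfer principle, it lies in $S_N(b+6/N)(\mathbb K)$. So $\omega(F_\gamma)\le b+6/N$. Let $N\to\infty$ and $b\to\kappa$.

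*Step 3: $\kappa\le\kappa'$, and $c_0(f)\le\kappa'$ for every $f\in\mathcal E(F)$.* Take a critical arc $\gamma$, with $\gamma_1$ of least order $l$. Take admissible $\Phi$ and $\nu$ for $F_\gamma$. Replace $t$ by a power of $t$, and then $y$ by $t^Ly$ with $L$ large. We may then write
$$\Phi=A(t)\big(y+tB(t,y)\big).$$
Here $A$ is a matrix over $t^{l+1}\mathbb R[[t]]$ with nonzero determinant, and $B$ is polynomial in $y$ over $\mathbb R[[t]]$, with $B(t,0)=0$.

Realize all these series by smooth functions, and put $\Psi(t,y)=\gamma(t)+(0,\Phi(t,y))$. For small $t>0$ and $|y|<3$, this map is a diffeomorphism onto its image. It satisfies $|\Psi|\asymp t^l$, and its Jacobian is comparable in modulus to a power of $t$. Each derivative of $\Psi^{-1}$ is bounded by a power of $1/t$.

Let $f_\alpha(t)$ be the Taylor coefficient of $y^\alpha$ in $f\circ\Psi$. It is flat whenever $\nu\cdot\alpha<1$. So for each $\eta>0$ we have $|f\circ\Psi|\le C\epsilon$ on the set
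$$\epsilon^\eta<t<2\epsilon^\eta,\qquad|y_i|\le\epsilon^{\nu_i}.$$
The image of this set has measure at least a constant times $\epsilon^{|\nu|+C'\eta}$, with $C'$ independent of $\eta$. Hence $c_0(f)\le|\nu|$.

Next define
$$v=\Big(\theta(y)\sum_{\nu\cdot\alpha<1}f_\alpha(t)y^\alpha\Big)\circ\Psi^{-1},$$
extended by zero. It is smooth near $0$ and flat there. At each point $\gamma(t)$ with $t>0$ small, the function $f-v$ has integrability index at most $|\nu|$. Since $\kappa\le1$, (U4) gives $\kappa\le|\nu|$. ∎

**Proof of Corollary E.** Let $n\le3$ and $f\in\mathcal E(F)$. Take $\varphi\ge0$ with $\varphi(0)>0$ and small support. By the Landau-type theorem [KN2, Theorem 5.1], $Z_f$ is singular at its abscissa of convergence. This abscissa tends to $-c_0(f)$ as the support shrinks.

Suppose $c_0(f)<\kappa$. By Theorem A the abscissa lies in the discrete set $-\mathcal R(F)$. So $c_0(f)\in\mathcal R(F)$, and $-c_0(f)$ is a pole for all such $\varphi$ with sufficiently small support.

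If $\kappa<\infty$, then $c_0\le\kappa\le1$ throughout $\mathcal E(F)$, by Steps 2 and 3. By Theorem A(1), all members of $\mathcal E(F)$ have the same poles in $\operatorname{Re}s>-\beta$, for each $\beta<\kappa$ and small supports. Thus either they all have the same index in $\mathcal R(F)$, or they all have index $\kappa$. In the second case Theorem C gives rationality.

If $\kappa=\infty$, then $c_0(f)\le n<\kappa$, so $c_0(f)$ is rational. Let $v$ be flat and put $f_\tau=f+\tau v$. By Lemma 4.1, the vector field $-v\nabla f_\tau/|\nabla f_\tau|^2$ is smooth near $0$ and flat there. Its flow for $0\le\tau\le1$ carries $f$ to $f+v$, by Moser's argument. So the two indices agree.

Finally let $n=4$. We use a variant of Varchenko's example [Va]. For $x\in\mathbb R^3$ and $\alpha>2$, put
$$f(x,t)=(|x|^2-a)^2+a^\alpha,\qquad a=e^{-1/t^2}.$$
Its Taylor series is $|x|^4$. For $1/2<c<3/4$ and fixed $\rho>0$, the substitution $x=\sqrt a\,z$ gives, as $a\to0$,
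$$\int_{|x|<\rho}f^{-c}dx\asymp1+a^{(1+\alpha)/2-\alpha c}.$$
No negative power of $a$ is integrable in $t$ near $0$. Therefore $c_0(f)=\frac12+\frac1{2\alpha}$, which takes every value in $(1/2,3/4)$. ∎
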